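\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\upshape\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Ker}{Ker}
\title{Commutator width of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
 In this paper, we prove that if $D$ is a central division algebra of degree $n$ over an arbitrary field,
 then every element of the commutator subgroup of $D^\times$ is a product of $n-1$ commutators.
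 The proof is elementary: a linear relation in $D$ allows us to remove one factor from a product of
 commutators. The same argument bounds the length of elements of $K_2(D)$ modulo an integer,
 under a condition on diagonal forms over the center.
 As an application, we show that an ultraproduct of function fields of threefolds over algebraically
 closed fields has cohomological dimension at most $3$.
\end{abstract}

\section{Introduction}
Let $D$ be a central division algebra of degree $n$ over a field $F$.
In \cite{Wang}, Wang proved that the commutator subgroup $[D^\times,D^\times]$ coincides with the kernel of
the reduced norm if $F$ is a number field or $n$ is square-free.
Platonov \cite{Platonov} showed that it can be strictly smaller in general.
We are then left with its definition as the union, over all $k$, of the sets of products of $k$ commutators.
A basic problem is whether this union stabilizes, that is, whether $D^\times$ has finite commutator width.
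This width also governs the linear groups over $D$: Egorchenkova and Gordeev \cite{EG} and
Gvozdevsky \cite{Gvozdevsky} estimated commutator lengths in $\GL_r(D)$ in terms of it.
We know of no published proof that it is finite for a general $D$.

In this paper, we solve the problem with a bound which is linear in $n$ and independent of $F$.
We also treat its analogue for $K_2$. For an integer $N\ge 1$, let $\phi_N(F)$ be the supremum of
the numbers of variables of the anisotropic diagonal forms of degree $N$ over $F$.
For example, $\phi_N(F)\le N^m$ if $F$ is a $C_m$ field.
The theorem below collects what we obtain.

\begin{thm}\label{thm:main}
 Let $D$ be a central division algebra of degree $n$ over a field $F$, $\ell$ a prime number,
 and $N$, $s$ positive integers.
 \begin{enumerate}
  \item Every element of $[D^\times,D^\times]$ is a product of $n-1$ commutators of elements of $D^\times$.
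  \item If $\phi_N(F)\le s$, then every element of $K_2(D)/NK_2(D)$ is represented by a product of
	$(s+1)^{n^2}$ Rehmann symbols (see Section \ref{subsec:K2}).
	If $F$ is a $C_m$ field, then $n^2N^m$ symbols suffice.
  \item There exists an integer $M=M(\ell,s)$ with the following property. Let $E$ be a field which
	contains a primitive $\ell$-th root of unity and satisfies $\phi_\ell(E)\le s$.
	If a symbol $\{a_1,a_2,a_3,a_4\}$ vanishes in $K^M_4(E)/\ell$, then
	$a_1\otimes a_2\otimes a_3\otimes a_4\in (E^\times/E^{\times\ell})^{\otimes 4}$ is a sum of
	at most $M$ Steinberg tensors (Definition \ref{defn:Steinberg-tensor}).
  \item The class of fields $E$ with $\phi_\ell(E)\le s$ and $\cd_\ell E\le 3$ is axiomatizable in the
	first-order language of rings. In particular, an ultraproduct of fields of transcendence degree
	at most $3$ over algebraically closed fields has cohomological dimension at most $3$.
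 \end{enumerate}
\end{thm}

The assertion i) shows that $[D^\times,D^\times]$ is the image of the $F$-points under a single word map.
It implies that $SK_1$ commutes with ultraproducts, and it bounds the commutator width of the linear groups
over $D$ (Corollaries \ref{cor:SK1} and \ref{cor:GL}).

The assertion iv) is related to Serre's question whether every $C_m$ field has cohomological dimension
at most $m$ \cite[II, 4.5]{Serre}. For $m\le 2$, the answer is affirmative by the work of Merkurjev and
Suslin. For a $C_3$ field $E$, the inequality $\cd_\ell E\le 3$ is known when $\ell=2$ or $3$,
while the bound of Krashen and Matzri for other primes grows like $\log_2\ell$; see \cite{KM} for
these results. The ultraproducts in iv) are $C_3$ fields, in general of infinite transcendence degree over
their fields of constants, and we obtain the expected bound for them at every prime.
We do not settle Serre's question for an arbitrary $C_3$ field.

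The closest earlier argument is due to Matzri \cite{Matzri}, who bounded the symbol length in the Brauer group
of a $C_m$ field. He constructs recursively a large linear space in a tensor product of symbol algebras,
whose elements can be moved into a single slot, and then finds an element which makes that slot degenerate.
We follow the same plan with noncommuting entries. The point is to write the commutators in the form
$[b_j,x_j^{-1}]$. We will see that the product $[b_k,x_k^{-1}]\cdots[b_1,x_1^{-1}]$ either can be shortened,
or can be rewritten with the same number of factors so that its first entry is
\[
 b_k+x_kb_{k-1}+x_kx_{k-1}b_{k-2}+\cdots+x_k\cdots x_2b_1.
\]
This expression is linear in the $b_j$. On the other hand, $[b_j,x_j^{-1}]$ does not change when $b_j$
is multiplied on the right by a nonzero element commuting with $x_j$. Hence i) is reduced to linear algebra,
and no hypothesis on $F$ is needed. The proofs of iii) and iv) combine ii) with a theorem of Kahn and Levine
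\cite{KL} on the reduced norm for $K_2$.

The paper is organized as follows. In Section 2, we prove some identities which are common to commutators
and Rehmann symbols, and state the results that we quote. Section 3 contains the shortening procedure and
the proofs of i) and ii); the proof of i) depends only on Sections \ref{subsec:pairings} and
\ref{subsec:reduction}. In Section 4, we compare $K_2$ of an ultraproduct with $K_2$ of its factors and
deduce iii) and iv).

\bigbreak

\noindent{\bfseries Notation}\quad
For elements $u$, $v$ of a group, we put ${}^uv=uvu^{-1}$ and $[u,v]=uvu^{-1}v^{-1}$.
A central simple algebra of degree $n$ has dimension $n^2$.
We write $K^M_*$ for Milnor $K$-theory and $\cd_\ell E$ for the $\ell$-cohomological dimension
of the absolute Galois group of $E$. The groups $K_2$ and $K^M_*$ are written additively,
except when we multiply elements inside a Steinberg group.

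\section{Preliminaries}
\subsection{Preliminaries on Steinberg pairings}\label{subsec:pairings}
Let $D$ be a division ring and $G$ a group, not necessarily commutative.

\begin{defn}
 A Steinberg pairing on $D$ with values in $G$ is a map $c\colon D^\times\times D^\times\longrightarrow G$
 satisfying the following conditions:
 \begin{description}
  \item[(S1)] $c(uv,w)=c({}^uv,{}^uw)\,c(u,w)$,
  \item[(S2)] $c(v,u)=c(u,v)^{-1}$,
  \item[(S3)] $c(u,v)=1$ if $u+v=1$.
 \end{description}
 We call the values of $c$ symbols, and denote by $\Sigma_k\subset G$ the set of products of $k$ symbols.
 In particular, $\Sigma_0=\{1\}$.
\end{defn}

\begin{exa}
 The commutator $c(u,v)=[u,v]$ is a Steinberg pairing with values in $D^\times$.
 The condition (S3) holds since $u$ commutes with $1-u$.
\end{exa}

\begin{lem}\label{lem:identities}
 Let $c$ be a Steinberg pairing and $u,v,w\in D^\times$.
 \begin{enumerate}
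  \item We have $c(u,vw)=c(u,v)\,c({}^vu,{}^vw)$.
  \item We have $c(1,u)=c(u,1)=1$.
  \item If $u$ and $v$ commute, then $c(u^{-1},v)=c(u,v)^{-1}=c(u,v^{-1})$.
  \item We have $c(u,-u)=c(u,-u^{-1})=1$.
 \end{enumerate}
\end{lem}

\begin{proof}
 We obtain i) by applying (S1) to $c(vw,u)$ and taking inverses.
 By (S1), we have $c(1,u)=c(1,u)^2$, which gives ii).
 For iii), expand $c(uu^{-1},v)=1$ by (S1) and $c(u,vv^{-1})=1$ by i).

 We prove iv). By ii), we may assume that $u\neq 1$. Then $-u=(1-u)(1-u^{-1})^{-1}$, and all the elements
 in this formula commute. Therefore i), iii) and (S3) give
 \[
  c(u,-u)=c(u,1-u)\,c\bigl(u,(1-u^{-1})^{-1}\bigr)=c(u,1-u)\,c(u^{-1},1-u^{-1})=1.
 \]
 Finally, $c(u,-u^{-1})=c(u,-u)^{-1}=1$ by iii).
\end{proof}

The next lemma is a noncommutative form of the familiar relation $\{a,b\}=\{a+b,-b/a\}$ in $K_2$ of a field.

\begin{lem}\label{lem:addition}
 Let $b,u\in D^\times$ and put $z=-u^{-1}b$.
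 \begin{enumerate}
  \item We have $c(b,u^{-1})=c(u,z)$.
  \item If $u+b\neq 0$, then $c(b,u^{-1})=c(u+b,z)$. If $u+b=0$, then $c(b,u^{-1})=1$.
 \end{enumerate}
\end{lem}

\begin{proof}
 By Lemma \ref{lem:identities}, we have
 \begin{align*}
  c(u,z)&=c(u,-u^{-1})\,c(u,u^{-1}bu)=c(u,u^{-1}bu),\\
  1&=c(b,u^{-1}u)=c(b,u^{-1})\,c(u^{-1}bu,u).
 \end{align*}
 These equalities and (S2) imply i).

 If $u+b=0$, then $z=1$ and thus $c(u,z)=1$. Otherwise $u+b=u(1-z)$ with $1-z\in D^\times$.
 By (S1) and (S3), we have
 \[
  c(u+b,z)=c(1-{}^uz,{}^uz)\,c(u,z)=c(u,z).
 \]
 Hence ii) follows from i).
\end{proof}

\begin{lem}\label{lem:stabilize}
 If $\Sigma_k\subset \Sigma_{k-1}$ for some $k\ge 1$, then the subgroup of $G$ generated by the symbols
 is equal to $\Sigma_{k-1}$.
\end{lem}

\begin{proof}
 Since $1$ is a symbol, the sets $\Sigma_j$ increase with $j$. By (S2), their union is the subgroup
 generated by the symbols. The assumption implies $\Sigma_j\subset \Sigma_{j-1}$ for every $j\ge k$.
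\end{proof}

\subsection{Preliminaries on $K_2$}\label{subsec:K2}
For a ring $R$, let $\St(R)$ be the stable Steinberg group, with the standard generators $x_{pq}(a)$
($p\neq q$, $a\in R$). Recall that $K_2(R)$ is the kernel of $\St(R)\longrightarrow \GL(R)$ and is central
in $\St(R)$ \cite[Section 5]{Milnor}. For $u\in R^\times$, put
\[
 w_{12}(u)=x_{12}(u)x_{21}(-u^{-1})x_{12}(u),\qquad h_{12}(u)=w_{12}(u)w_{12}(-1).
\]

\begin{defn}
 For a division ring $D$ and $u,v\in D^\times$, we call
 \[
  c_D(u,v)=h_{12}(u)h_{12}(v)h_{12}(vu)^{-1}\in \St(D)
 \]
 a Rehmann symbol. We denote by $U(D)$ the subgroup of $\St(D)$ generated by these elements.
\end{defn}

The image of $c_D(u,v)$ in $\GL(D)$ is the diagonal matrix with entries $[u,v],1,1,\ldots$.
If $D$ is commutative, $c_D(u,v)$ is the usual symbol $\{u,v\}$.

\begin{thm}[Rehmann \cite{Rehmann}]\label{thm:Rehmann}
 The map $c_D$ is a Steinberg pairing, and $U(D)$ contains $K_2(D)$. Thus we have a central extension
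 \[
  1\longrightarrow K_2(D)\longrightarrow U(D)\longrightarrow [D^\times,D^\times]\longrightarrow 1,
 \]
 in which $c_D(u,v)$ is mapped to $[u,v]$.
\end{thm}

The remaining results in this subsection are used only in Section 4.
Let $\ell$ be a prime number invertible in a field $F$. By the norm residue theorem,
the Galois symbol
\[
 h\colon K^M_q(F)/\ell\longrightarrow H^q(F,\mu_\ell^{\otimes q})
\]
is an isomorphism. This is due to Merkurjev and Suslin \cite{MS} for $q=2$,
and to Rost and Voevodsky \cite{Voevodsky} in general.

\begin{thm}\label{thm:Nrd}
 Let $A$ be a central simple algebra over a field $F$.
 \begin{enumerate}
  \item {\upshape (Suslin \cite{Suslin})} There is a reduced norm homomorphism
	$\Nrd\colon K_2(A)\longrightarrow K_2(F)$. It commutes with extensions of the base field,
	and it is the Morita isomorphism if $A$ is a matrix algebra.
	Moreover, if $L$ is the function field of the Severi--Brauer variety of $A$, then
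	$K_2(F)\longrightarrow K_2(L)$ is injective.
  \item {\upshape (Kahn and Levine \cite{KL})} Assume that the degree of $A$ is a prime number $\ell$
	invertible in $F$, and let $[A]\in H^2(F,\mu_\ell)$ be its class. Then the sequence
	\[
	 K_2(A)\xrightarrow{\ \Nrd\ }K_2(F)\xrightarrow{\ \beta\mapsto [A]\cup h(\beta)\ }
	 H^4(F,\mu_\ell^{\otimes 3})
	\]
	is exact.
 \end{enumerate}
\end{thm}

\begin{cor}\label{cor:annihilator}
 Assume that $F$ contains a primitive $\ell$-th root of unity $\zeta$. Let $a_1,a_2\in F^\times$, and let
 $A=(a_1,a_2)_\zeta$ be the symbol algebra of degree $\ell$. Then an element $\beta\in K_2(F)$ lies in
 $\Nrd K_2(A)$ if and only if $\{a_1,a_2\}\cdot\beta$ vanishes in $K^M_4(F)/\ell$.
\end{cor}

\begin{proof}
 If we trivialize $\mu_\ell$ by $\zeta$, then $[A]$ is equal to $h(\{a_1,a_2\})$ up to sign.
 Thus the claim follows from Theorem \ref{thm:Nrd} ii) and the injectivity of $h$ in degree $4$.
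\end{proof}

\subsection{Preliminaries on diagonal forms}
The following lemma is standard.

\begin{lem}\label{lem:diagonal}
 Let $W$ be a vector space of dimension $r$ over a field $F$ and $N\ge 1$ an integer.
 Assume one of the following:
 \begin{itemize}
  \item $\phi_N(F)\le s$ and $k=(s+1)^r$,
  \item $F$ is a $C_m$ field and $k=rN^m+1$.
 \end{itemize}
 Then, for all $w_1,\ldots,w_k\in W$, there exist $\lambda_1,\ldots,\lambda_k\in F$, not all zero,
 such that $\sum_j\lambda_j^Nw_j=0$.
\end{lem}

\begin{proof}
 In the second case, we have $r$ forms of degree $N$ in more than $rN^m$ variables.
 They have a common nontrivial zero by the theorem of Lang and Nagata \cite{Nagata}.

 In the first case, we use induction on $r$, the case $r=0$ being trivial.
 Take a nonzero linear form $f$ on $W$, and divide the indices into $(s+1)^{r-1}$ blocks of size $s+1$.
 For each block $B$, there exist $\mu_j\in F$ ($j\in B$), not all zero, such that
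 $w_B=\sum_{j\in B}\mu_j^Nw_j$ lies in $\Ker f$. The induction hypothesis gives a nontrivial relation
 $\sum_B\nu_B^Nw_B=0$. It suffices to put $\lambda_j=\nu_B\mu_j$ for $j\in B$.
\end{proof}

By taking a finite extension of $F$ as $W$, we obtain the following:

\begin{cor}\label{cor:finite-ext}
 If $\phi_N(F)\le s$ and $E/F$ is an extension of degree $r$, then $\phi_N(E)<(s+1)^r$.
\end{cor}

\section{Shortening products of symbols}
\subsection{Reduction step}\label{subsec:reduction}
In this subsection, $D$ is an arbitrary division ring and $c$ is a Steinberg pairing on $D$.
First we show how to move an entry of a symbol into the adjacent symbol.

\begin{lem}\label{lem:exchange}
 For $b,x,v,w\in D^\times$, we have
 \[
  c(b,x^{-1})\,c(v,w)\in c\bigl(b,(xv)^{-1}\bigr)\Sigma_1.
 \]
\end{lem}

\begin{proof}
 Put $a=x^{-1}bx$ and $y=-v^{-1}a$. Since $(xv)^{-1}=x^{-1}\cdot xv^{-1}x^{-1}$,
 Lemma \ref{lem:identities} i) and Lemma \ref{lem:addition} i) give
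 \[
  c\bigl(b,(xv)^{-1}\bigr)=c(b,x^{-1})\,c(a,v^{-1})=c(b,x^{-1})\,c(v,y).
 \]
 On the other hand, by applying Lemma \ref{lem:identities} i) to $w=y\cdot y^{-1}w$, we have
 \[
  c(v,w)=c(v,y)\,c(yvy^{-1},wy^{-1}).
 \]
 Therefore $c(b,x^{-1})\,c(v,w)=c\bigl(b,(xv)^{-1}\bigr)\,c(yvy^{-1},wy^{-1})$.
\end{proof}

All our results rest on the next proposition.

\begin{prop}\label{prop:reduction}
 Let $k\ge 1$ be an integer, $b_1,\ldots,b_k,x_1,\ldots,x_k$ elements of $D^\times$, and $J$ a nonempty subset of
 $\{1,\ldots,k\}$. Put
 \[
  g=c(b_k,x_k^{-1})\,c(b_{k-1},x_{k-1}^{-1})\cdots c(b_1,x_1^{-1}),\qquad
  v=\sum_{j\in J}x_kx_{k-1}\cdots x_{j+1}b_j,
 \]
 where the term for $j=k$ is $b_k$. Then at least one of the following holds:
 \begin{itemize}
  \item[\upshape (a)] $g\in \Sigma_{k-1}$.
  \item[\upshape (b)] $v\neq 0$, and $g\in c(v,w)\Sigma_{k-1}$ for some $w\in D^\times$.
 \end{itemize}
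\end{prop}

\begin{proof}
 We use induction on $k$. If $J=\{k\}$, then $v=b_k$ and (b) holds with $w=x_k^{-1}$.
 This covers the case $k=1$.

 Assume that $J'=J\setminus \{k\}$ is nonempty, and put
 \[
  g'=c(b_{k-1},x_{k-1}^{-1})\cdots c(b_1,x_1^{-1}),\qquad v'=\sum_{j\in J'}x_{k-1}\cdots x_{j+1}b_j.
 \]
 We have $g=c(b_k,x_k^{-1})g'$. If $g'\in\Sigma_{k-2}$, then (a) holds.
 Otherwise, by the induction hypothesis, $v'\neq 0$ and $g'\in c(v',w')\Sigma_{k-2}$ for some
 $w'\in D^\times$. Put $u=x_kv'\in D^\times$. By Lemma \ref{lem:exchange}, we have
 \[
  g\in c(b_k,x_k^{-1})\,c(v',w')\Sigma_{k-2}\subset c(b_k,u^{-1})\Sigma_{k-1}.
 \]
 If $k\notin J$, then $v=u$, and (b) follows from Lemma \ref{lem:addition} i).
 If $k\in J$, then $v=u+b_k$. In this case, Lemma \ref{lem:addition} ii) gives (b) when $v\neq 0$,
 and (a) when $v=0$.
\end{proof}

\subsection{Commutator width}
In the rest of this section, $D$ is a central division algebra of degree $n$ over a field $F$.

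\begin{thm}\label{thm:width}
 Every element of $[D^\times,D^\times]$ is a product of $n-1$ commutators.
\end{thm}

\begin{proof}
 We take the commutator as $c$. By Lemma \ref{lem:stabilize}, it suffices to show that
 every $g\in\Sigma_n$ belongs to $\Sigma_{n-1}$. Write
 \[
  g=[b_n,x_n^{-1}]\cdots[b_1,x_1^{-1}]\qquad (b_j,x_j\in D^\times).
 \]
 Let $Z_j$ be the centralizer of $x_j$ in $D$. The field $F(x_j)$ is contained in a maximal subfield of $D$,
 which has dimension $n$ over $F$ and lies in $Z_j$. Thus $\dim_FZ_j\ge n$. Consider the $F$-linear map
 \[
  Z_1\oplus\cdots\oplus Z_n\longrightarrow D/F,\qquad
  (e_1,\ldots,e_n)\longmapsto \sum_{j=1}^nx_n\cdots x_{j+1}b_je_j \bmod F.
 \]
 Its source has dimension at least $n^2$, while its target has dimension $n^2-1$.
 Take a nonzero element $(e_1,\ldots,e_n)$ of its kernel and put $J=\{j\mid e_j\neq 0\}$.

 For $j\in J$, we have $[b_je_j,x_j^{-1}]=[b_j,x_j^{-1}]$, since $e_j$ commutes with $x_j$.
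 Therefore we may replace $b_j$ by $b_je_j$ for every $j\in J$ without changing $g$.
 After this replacement, the element $v$ in Proposition \ref{prop:reduction} lies in $F$.
 In the case (a) of that proposition, there is nothing more to prove.
 In the case (b), we have $[v,w]=1$ since $v$ is central, and again $g\in\Sigma_{n-1}$.
\end{proof}

\begin{rem}
 The proof is constructive: to remove one commutator, we solve one system of linear equations over $F$
 and apply the formulas in Lemmas \ref{lem:addition} and \ref{lem:exchange}.
 The bound $n-1$ is optimal for $n\le 2$. We make no claim of optimality for larger $n$.
\end{rem}

Recall that $SK_1(D)$ is the quotient of the kernel of $\Nrd\colon D^\times\longrightarrow F^\times$
by $[D^\times,D^\times]$.

\begin{cor}\label{cor:SK1}
 Let $(D_i)_{i\in I}$ be central division algebras of degree $n$ over fields $F_i$,
 and $D_*$ their ultraproduct with respect to an ultrafilter on $I$.
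 Then $SK_1(D_*)$ is naturally isomorphic to the ultraproduct of the groups $SK_1(D_i)$.
\end{cor}

\begin{proof}
 The ring $D_*$ is a central division algebra of degree $n$ over the ultraproduct of the $F_i$.
 It is split by an ultraproduct of splitting fields of the $D_i$, so its reduced norm is computed
 componentwise. Hence the kernel of the reduced norm commutes with the ultraproduct.
 By Theorem \ref{thm:width}, so does the commutator subgroup.
\end{proof}

For $r\ge 2$, let $E_r(D)$ be the subgroup of $\GL_r(D)$ generated by the elementary transvections.

\begin{cor}\label{cor:GL}
 Assume that $n\ge 2$ and $r\ge 2$. Then every noncentral element of $E_r(D)$ is a product of $n-1$
 commutators of elements of $\GL_r(D)$. If $r\ge 3$, the quotient of $E_r(D)$ by its center has
 commutator width at most $n-1$.
\end{cor}

\begin{proof}
 Suppose that every element of $[D^\times,D^\times]$ is a product of $k\ge 1$ commutators.
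 By the main theorem of \cite{EG}, every noncentral element of $E_r(D)$ is then a product of $k$ commutators
 of elements of $\GL_r(D)$, and also of elements of $E_r(D)$ if $r\ge 3$.
 By Theorem \ref{thm:width}, we can take $k=n-1$.
\end{proof}

\subsection{Length of elements of $K_2(D)$}
Unlike a commutator, a Rehmann symbol can change when one of its entries is multiplied by a scalar.
Modulo $NK_2(D)$, however, we are still free to multiply by the $N$-th power of a scalar.

\begin{thm}\label{thm:K2}
 Let $N\ge 1$ be an integer. Assume that $\phi_N(F)\le s$ and $k=(s+1)^{n^2}$, or that
 $F$ is a $C_m$ field and $k=n^2N^m+1$. Then every element of $U(D)$, and in particular every element
 of $K_2(D)$, is congruent modulo $NK_2(D)$ to a product of $k-1$ Rehmann symbols.
\end{thm}

\begin{proof}
 Put $G=U(D)/NK_2(D)$, and let $c$ be the Steinberg pairing with values in $G$ induced by $c_D$.
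 The group $G$ is generated by the symbols. For $\lambda\in F^\times$ and $b,y\in D^\times$,
 repeated use of (S1) gives
 \[
  c_D(\lambda^Nb,y)=c_D(b,y)\,c_D(\lambda,y)^N.
 \]
 Since $[\lambda,y]=1$, the element $c_D(\lambda,y)$ lies in $K_2(D)$. Hence $c(\lambda^Nb,y)=c(b,y)$.

 By Lemma \ref{lem:stabilize}, it suffices to show that every element
 $g=c(b_k,x_k^{-1})\cdots c(b_1,x_1^{-1})$ of $\Sigma_k$ lies in $\Sigma_{k-1}$.
 By Lemma \ref{lem:diagonal} for $W=D$, there exist $\lambda_1,\ldots,\lambda_k\in F$, not all zero, such that
 \[
  \sum_{j=1}^k\lambda_j^Nx_k\cdots x_{j+1}b_j=0.
 \]
 Put $J=\{j\mid \lambda_j\neq 0\}$, and replace $b_j$ by $\lambda_j^Nb_j$ for every $j\in J$.
 This does not change $g$, and the element $v$ in Proposition \ref{prop:reduction} becomes $0$.
 Thus the case (b) cannot occur, and we conclude that $g\in \Sigma_{k-1}$.
\end{proof}

Now we have proved Theorem \ref{thm:main} i) and ii).

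\section{Application to Galois cohomology}
We fix a prime number $\ell$ throughout this section.

\subsection{$K_2$ of ultraproducts}
Let $\U$ be an ultrafilter on a set $I$. We say that a property holds for almost all $i$ if it holds on a set
belonging to $\U$. For a family of rings $(R_i)_{i\in I}$, we write $R_*=\prod_\U R_i$ for its ultraproduct,
and $(a_i)$ for the class of a family of elements.

The assignment $x_{pq}((a_i))\longmapsto (x_{pq}(a_i))$ respects the Steinberg relations, and thus defines
a homomorphism $\St(R_*)\longrightarrow \prod_\U\St(R_i)$. A given word in the generators involves only
finitely many rows and columns. Hence, if its image in $\GL(R_*)$ is trivial, the image of its $i$-th component
in $\GL(R_i)$ is trivial for almost all $i$. Therefore we obtain a homomorphism
\[
 \delta\colon K_2(R_*)\longrightarrow \prod\nolimits_\U K_2(R_i),
\]
which is functorial in the family $(R_i)$.
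If the $R_i$ are fields, $\delta$ sends $\{(a_i),(b_i)\}$ to $(\{a_i,b_i\})$.

\begin{lem}\label{lem:Nrd-ultra}
 For each $i\in I$, let $A_i$ be a central simple algebra of degree $\ell$ over a field $F_i$.
 If $\xi\in K_2(A_*)$ and $\delta(\xi)=(\xi_i)$, then $\delta(\Nrd \xi)=(\Nrd \xi_i)$.
\end{lem}

\begin{proof}
 Let $L_i$ be the function field of the Severi--Brauer variety of $A_i$, and fix an isomorphism
 $A_i\otimes_{F_i}L_i\cong M_\ell(L_i)$. As the $A_i$ have the same finite dimension,
 these isomorphisms induce $A_*\otimes_{F_*}L_*\cong M_\ell(L_*)$.

 For a field $L$, the Morita isomorphism $K_2(M_\ell(L))\longrightarrow K_2(L)$ comes from the homomorphism
 of Steinberg groups which sends $x_{pq}(T)$, for $T=(T_{\alpha\beta})\in M_\ell(L)$, to
 \[
  \prod_{1\le \alpha,\beta\le \ell}x_{(p-1)\ell+\alpha,\,(q-1)\ell+\beta}(T_{\alpha\beta}).
 \]
 Hence it commutes with $\delta$. By Theorem \ref{thm:Nrd} i), the image of $\Nrd\xi$ in $K_2(L_*)$
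 is the image of $\xi$ under
 \[
  K_2(A_*)\longrightarrow K_2\bigl(M_\ell(L_*)\bigr)\longrightarrow K_2(L_*),
 \]
 and similarly for each $\xi_i$. Therefore $\delta(\Nrd\xi)$ and $(\Nrd\xi_i)$ have the same image in
 $\prod_\U K_2(L_i)$. Since $K_2(F_i)\longrightarrow K_2(L_i)$ is injective for every $i$, they are equal.
\end{proof}

\begin{lem}\label{lem:K2-injective}
 Let $(F_i)_{i\in I}$ be fields, each containing a primitive $\ell$-th root of unity $\zeta_i$.
 Let $\gamma\in K_2(F_*)$ and $\delta(\gamma)=(\gamma_i)$. If $\gamma_i\in\ell K_2(F_i)$ for almost all $i$,
 then $\gamma\in \ell K_2(F_*)$.
\end{lem}

\begin{proof}
 Write $\gamma=\sum_{j=1}^t\{a_j,b_j\}$ and put $\zeta=(\zeta_i)$.
 The algebra $B=\bigotimes_{j=1}^t(a_j,b_j)_\zeta$ is the ultraproduct of the corresponding algebras $B_i$
 over $F_i$. By the assumption, $B_i\cong M_{\ell^t}(F_i)$ for almost all $i$.
 Thus $B$ is split, and $h(\gamma)=0$. The theorem of Merkurjev and Suslin gives $\gamma\in\ell K_2(F_*)$.
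\end{proof}

\subsection{Vanishing of symbols of degree four}
An element of $\prod_\U K_2(A_i)$ comes from $K_2(A_*)$ as soon as its components are given by words of
bounded length. Theorem \ref{thm:K2} provides such words modulo $\ell$, and leads to the following:

\begin{prop}\label{prop:symbol-ultra}
 Let $s\ge 1$ be an integer. For each $i\in I$, let $F_i$ be a field which contains a primitive $\ell$-th root of
 unity $\zeta_i$ and satisfies $\phi_\ell(F_i)\le s$. Let $a_p=(a_{p,i})\in F_*^\times$ for $1\le p\le 4$.
 If $\{a_{1,i},a_{2,i},a_{3,i},a_{4,i}\}$ vanishes in $K^M_4(F_i)/\ell$ for almost all $i$, then
 $\{a_1,a_2,a_3,a_4\}$ vanishes in $K_4^M(F_*)/\ell$.
\end{prop}

\begin{proof}
 Put $A_i=(a_{1,i},a_{2,i})_{\zeta_i}$ and $\zeta=(\zeta_i)$. Then $A_*=(a_1,a_2)_\zeta$.
 If $A_i$ is split for almost all $i$, then $A_*$ is split, so $\{a_1,a_2\}\in \ell K_2(F_*)$ and the claim holds.
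 Since $\ell$ is a prime, after shrinking $I$ we may therefore assume that every $A_i$ is a division algebra,
 and that the symbol over $F_i$ vanishes for every $i$. Then $A_*$ is also a division algebra.

 By Corollary \ref{cor:annihilator}, there exists $\eta_i\in K_2(A_i)$ such that
 $\Nrd\eta_i=\{a_{3,i},a_{4,i}\}$. Put $t=(s+1)^{\ell^2}-1$. By Theorem \ref{thm:K2}, there exist
 $u_{j,i},v_{j,i}\in A_i^\times$ for $1\le j\le t$ such that
 \[
  \xi_i=c_{A_i}(u_{1,i},v_{1,i})\cdots c_{A_i}(u_{t,i},v_{t,i})
 \]
 is congruent to $\eta_i$ modulo $\ell K_2(A_i)$. In particular $\xi_i$ lies in $K_2(A_i)$, which means that
 $[u_{1,i},v_{1,i}]\cdots[u_{t,i},v_{t,i}]=1$.

 As $t$ is independent of $i$, we can put $u_j=(u_{j,i})$, $v_j=(v_{j,i})$ and
 \[
  \xi=c_{A_*}(u_1,v_1)\cdots c_{A_*}(u_t,v_t)\in U(A_*).
 \]
 We have $[u_1,v_1]\cdots[u_t,v_t]=1$, and thus $\xi\in K_2(A_*)$.
 By the definition of Rehmann symbols, $\delta(\xi)=(\xi_i)$. Hence Lemma \ref{lem:Nrd-ultra} gives
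 \[
  \delta\bigl(\{a_3,a_4\}-\Nrd\xi\bigr)=\bigl(\Nrd(\eta_i-\xi_i)\bigr),
 \]
 and every component on the right lies in $\ell K_2(F_i)$. By Lemma \ref{lem:K2-injective},
 $\{a_3,a_4\}$ is congruent to $\Nrd\xi$ modulo $\ell K_2(F_*)$. Therefore we have
 \[
  \{a_1,a_2,a_3,a_4\}=\{a_1,a_2\}\cdot\Nrd\xi=0\quad\text{in $K_4^M(F_*)/\ell$},
 \]
 where the last equality is Corollary \ref{cor:annihilator} for the field $F_*$.
\end{proof}

\begin{defn}\label{defn:Steinberg-tensor}
 Let $E$ be a field and put $V=E^\times/E^{\times\ell}$. A Steinberg tensor is an element
 $b_1\otimes b_2\otimes b_3\otimes b_4$ of $V^{\otimes 4}$, where $b_1,\ldots,b_4\in E^\times$ satisfy
 $b_p+b_{p+1}=1$ for some $p$. For an integer $M\ge 0$ and $a=(a_1,\ldots,a_4)\in (E^\times)^4$,
 we denote by $\theta_M(a)$ the condition that $a_1\otimes a_2\otimes a_3\otimes a_4$ is a sum of
 at most $M$ Steinberg tensors.
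\end{defn}

The group $K_4^M(E)/\ell$ is the quotient of $V^{\otimes 4}$ by the subgroup generated by the Steinberg tensors.
As $V^{\otimes 4}$ is killed by $\ell$, every element of this subgroup is a sum of Steinberg tensors.
Thus $\{a_1,\ldots,a_4\}$ vanishes in $K_4^M(E)/\ell$ if and only if $\theta_M(a)$ holds for some $M$.

\begin{lem}\label{lem:first-order}
 For each $M$, the condition $\theta_M$ is expressed by a first-order formula in the language of rings,
 independent of $E$.
\end{lem}

\begin{proof}
 Consider a fixed sum of pure tensors whose entries are taken from variables $b_1,\ldots,b_t\in E^\times$.
 Let $V_0\subset V$ be the subspace spanned by their classes. Since $V_0^{\otimes 4}\longrightarrow V^{\otimes 4}$
 is injective, the vanishing of the sum depends only on the linear relations among these classes.
 In other words, it depends only on which of the finitely many monomials $b_1^{e_1}\cdots b_t^{e_t}$
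 with $0\le e_j<\ell$ are $\ell$-th powers. This is a first-order condition on $b_1,\ldots,b_t$.
 We obtain $\theta_M$ by quantifying over the entries of at most $M$ Steinberg tensors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} iii)]
 Suppose that there is no such integer. Then, for each integer $i\ge 0$, there exist a field $F_i$ and
 an element $a^{(i)}\in (F_i^\times)^4$ such that
 \begin{itemize}
  \item $F_i$ contains a primitive $\ell$-th root of unity and $\phi_\ell(F_i)\le s$,
  \item the symbol attached to $a^{(i)}$ vanishes in $K_4^M(F_i)/\ell$,
  \item and $\theta_i(a^{(i)})$ does not hold.
 \end{itemize}
 Take a nonprincipal ultrafilter on the set of nonnegative integers, and put $a=(a^{(i)})\in (F_*^\times)^4$.
 By Proposition \ref{prop:symbol-ultra}, $\theta_M(a)$ holds in $F_*$ for some $M$.
 By Lemma \ref{lem:first-order} and \L o\'s's theorem, $\theta_M(a^{(i)})$ holds for almost all $i$,
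 and hence for some $i\ge M$. This is a contradiction.
\end{proof}

\subsection{Cohomological dimension}
To complete the proof of Theorem \ref{thm:main}, we use the following well-known criterion.

\begin{lem}\label{lem:cd}
 Let $F$ be a field in which $\ell$ is invertible. Then $\cd_\ell F\le 3$ if and only if
 $K_4^M(E)/\ell=0$ for every finite separable extension $E/F$ containing a primitive $\ell$-th root of unity.
\end{lem}

\begin{proof}
 For such an extension $E$, the norm residue theorem gives $K_4^M(E)/\ell\cong H^4(E,\Z/\ell\Z)$.
 Hence the condition is necessary. Conversely, assume the condition, and let $P$ be an $\ell$-Sylow subgroup of
 the absolute Galois group of $F$. The fixed field of $P$ contains the $\ell$-th roots of unity,
 so it is a filtered union of extensions $E$ as above. Therefore $H^4(P,\Z/\ell\Z)=0$.
 As $P$ is a pro-$\ell$ group, we have $\cd_\ell F=\cd_\ell P\le 3$ by \cite[I, 3.3 and 4.1]{Serre}.
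\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} iv)]
 The condition $\phi_\ell(F)\le s$ on a field $F$ is a first-order sentence. Let $F$ be a field satisfying it.
 If the characteristic of $F$ is $\ell$, then $\cd_\ell F\le 1$ by \cite[II, 2.2]{Serre},
 and no further axiom is required.

 Assume that $\ell$ is invertible in $F$. For $r\ge 1$, put $M_r=M\bigl(\ell,(s+1)^r\bigr)$ and consider
 the following condition:
 \begin{quote}
  $(*_r)$\quad For every separable extension $E/F$ of degree $r$ containing a primitive $\ell$-th root of unity,
  and for every $a\in (E^\times)^4$, the condition $\theta_{M_r}(a)$ holds in $E$.
 \end{quote}
 By Corollary \ref{cor:finite-ext}, Theorem \ref{thm:main} iii) and Lemma \ref{lem:cd},
 we have $\cd_\ell F\le 3$ if and only if $(*_r)$ holds for every $r$.
 The separable extensions of degree $r$ are the rings $F[T]/(f)$, where $f$ is a monic, irreducible and separable
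 polynomial of degree $r$. They are interpreted in $F$ uniformly in the coefficients of $f$.
 Hence, by Lemma \ref{lem:first-order}, $(*_r)$ is a first-order sentence.
 This proves that the class is axiomatizable, and in particular closed under ultraproducts.

 Finally, a field of transcendence degree at most $3$ over an algebraically closed field is a $C_3$ field and
 has cohomological dimension at most $3$ \cite[II, 4.2 and 4.5]{Serre}.
 Thus it belongs to the class above with $s=\ell^3$, and so does every ultraproduct of such fields.
 Since $\ell$ is arbitrary, the last assertion follows.
\end{proof}

\end{document}
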